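\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\numberwithin{equation}{section}

\newcommand{\BD}{\mathbb D}
\newcommand{\BT}{\mathbb T}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CR}{\mathcal R}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\wind}{wind}

\begin{document}

\title{The sharp strong Szeg\H o theorem\\ for matrix weights\\
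and winding numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a positive matrix measure on the unit circle, we give a necessary
and sufficient condition for the strong Szeg\H o limit of its block
Toeplitz determinants to be finite. Neither the density $W$ nor its
inverse is assumed to be bounded. The condition is an $H^{1/2}$
condition in the invariant metric on positive matrices, and it is
strictly stronger than $\log W\in H^{1/2}$. We also describe the full
rank vector stationary sequences whose canonical correlations belong
to $\ell^p$, $1<p<\infty$.
\end{abstract}

\section{Introduction and main result}

Let $\BD$ be the unit disc, $\BT$ its boundary and $m$ the normalized
arc length on $\BT$. We write $\om_\la$ for the harmonic measure at
$\la\in\BD$ and $d\nu=(1-|\la|^2)^{-2}\,dA$ for the hyperbolic area.
The Poisson integral of a function or a measure $f$ on $\BT$ is denoted
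by $f(\la)$. Thus in $\log\det W(\la)$ the Poisson integral is taken
first, and in $(\log\det W)(\la)$ it is taken last.

Fix an integer $r\ge1$. For an $r\times r$ matrix $A$, $|A|$ is its
Hilbert--Schmidt norm and $\|A\|$ its operator norm. Let $H^2_r$ be the
Hardy space of $\BC^r$-valued functions, $H^2_{-,r}$ its orthogonal
complement in $L^2_r(\BT)$, and $\BP_+$, $\BP_-$ the projections onto
these spaces. The Toeplitz and Hankel operators with a symbol
$V\in L^\infty_{r\times r}$ are
\[
T_Vh=\BP_+(Vh),\qquad H_Vh=\BP_-(Vh),\qquad h\in H^2_r .
\]
The Schatten classes are denoted by $S_p$.

Let $\mu=Wm+\mu_s$ be a finite positive $r\times r$ matrix measure on
$\BT$ with singular part $\mu_s$. Put $D_0=1$ and
\[
D_n=\det\big(\widehat\mu(j-k)\big)_{j,k=0}^{n-1},\qquad
\Gamma=\exp\int_\BT\log\det W\,dm .
\]
If $\Gamma>0$, we say that $\mu$ satisfies the Szeg\H o condition and
that $W$ is a \emph{Szeg\H o weight}. Our starting point is classical.

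\begin{known}[see \cite{WM}, \cite{HL}, \cite{DPS}]\label{thA}
(1) If all $D_n$ are positive, then $D_{n+1}/D_n$ decreases to $\Gamma$.

(2) Every Szeg\H o weight can be written as $W=F^*F=GG^*$, where
$F,G\in H^2_{r\times r}$ have outer determinants. These factors are
unique up to constant unitary matrices.

(3) A function in $H^2_{r\times r}$ has an outer determinant if and only
if its products with vector polynomials are dense in $H^2_r$.
\end{known}

Under the Szeg\H o condition, therefore, the increasing limit
\[
E(\mu)=\lim_{n\to\infty}D_n/\Gamma^n\in[1,\infty]
\]
exists. For scalar measures it is known exactly when it is finite.

\begin{known}[Ibragimov \cite{Ibr}, Golinskii and Ibragimov \cite{GI}]
\label{thB}
Let $r=1$ and $\Gamma>0$. Then $E(\mu)<\infty$ if and only if $\mu_s=0$
and $\log W\in H^{1/2}$.
\end{known}

The purpose of this paper is to find the corresponding criterion for
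every $r$. For positive definite matrices $A$, $B$, consider the
Thompson distance
\[
\de(A,B)=\big\|\log(A^{-1/2}BA^{-1/2})\big\|
=\max_{v\ne0}\Big|\log\frac{\langle Bv,v\rangle}{\langle Av,v\rangle}\Big| .
\]
For $1<p<\infty$, let $\CB_p$ be the class of Szeg\H o weights such that
\begin{equation}\label{Bp}
\iint_{\BT\times\BT}\frac{\de\big(W(s),W(t)\big)^p}{|s-t|^2}
\,dm(s)\,dm(t)<\infty .
\end{equation}

The \emph{future} $\CH_+$ and the \emph{past} $\CH_-$ are the closed
spans in $L^2(\mu)$ of the functions $z^ne$, $e\in\BC^r$, with $n\ge0$
and with $n<0$, respectively. Let $\Pi_\pm$ be the orthogonal
projections onto them. The singular numbers of $\Pi_-\Pi_+$ are called
the canonical correlations. Finally, put
\[
\ga(\la)=(1-|\la|^2)\,
\big|\mu(\la)^{-1/2}\,\partial\mu(\la)\,\mu(\la)^{-1/2}\big|,
\qquad \partial=\partial/\partial\la .
\]
Section 2 is devoted to the following theorem.

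\begin{thm}\label{th1}
Suppose that $\mu$ satisfies the Szeg\H o condition.

(1) $E(\mu)<\infty$ if and only if $\mu_s=0$ and $W\in\CB_2$. This is
also equivalent to
\begin{equation}\label{entropy}
\int_\BT\log\det\mu(\rho t)\,dm(t)-\log\Gamma=O(1-\rho),\qquad\rho\to1- .
\end{equation}

(2) For each $p\in(1,\infty)$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\Pi_-\Pi_+\in S_p$ and $\|\Pi_-\Pi_+\|<1$;
\item[(b)] $\mu_s=0$ and $(1-|\la|^2)\,|F'(\la)F(\la)^{-1}|\in L^p(\nu)$;
\item[(c)] $\mu_s=0$ and $W\in\CB_p$;
\item[(d)] $\ga\in L^p(\nu)$.
\end{itemize}
For $p=2$ they are equivalent to $E(\mu)<\infty$.
\end{thm}

In \S3 we drop the requirement $\|\Pi_-\Pi_+\|<1$. A polynomial factor
then appears, and the degree of its determinant is a winding number
(Theorem~\ref{th2}). We also show there that Theorem~\ref{thB}, read
literally, is false for $r\ge2$ (Theorem~\ref{th3}). Some questions are
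collected in \S4.

One motivation comes from prediction theory. For a stationary Gaussian
sequence with spectral measure $\mu$, the number $\frac12\log E(\mu)$ is
the mutual information between the past and the future. So
Theorem~\ref{th1} says when this information is finite, and
Theorem~\ref{th2} says when it tends to zero as the time gap grows.

One step of our proof follows Yakubovich's study \cite{Y} of vector
semi-Fredholm Toeplitz operators. He splits off an outer factor to make
the symbol unitary, approximates it by an analytic matrix function so
that the quotient is at distance less than one from the identity, and
takes determinants. This reduces a matrix problem to the winding of a
scalar function. The theorems of \cite{Y} concern continuous symbols and
are not applied here, but we use the same winding argument to compute an
index. Our unitary symbol
is $U=G^*F^{-1}$, and near a point $\la$ we approximate it by
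$G(\la)^*F(\la)^{-1}$. Moduli of determinants bound the error, and their
arguments give the index of $T_U$.

The scalar theory is complete. Besides Theorem~\ref{thB}, for which see
also \cite[Chapter 6]{Sim}, the compactness of $\Pi_-\Pi_+$ was
characterized by Helson and Sarason \cite{HS}, \cite{Sar}, its
membership in $S_2$ by Ibragimov and Solev (see \cite[Chapter IV]{IR}),
and its membership in $S_p$ by Peller (see \cite{PK}, \cite{Pel}).

For $r\ge2$, Widom's theorem \cite{Wid}, \cite{BS} gives
$E(\mu)=\det T_WT_{W^{-1}}<\infty$ if $\mu_s=0$, $W\in H^{1/2}$ and both
$W$ and $W^{-1}$ are bounded. Peller \cite{Pel90}, \cite{Pel} studied
regularity conditions for vector processes through the symbol $U$, and
his methods cover densities that are bounded above and below. For such
densities $\de(W(s),W(t))$ is comparable to $|W(s)-W(t)|$. For general
densities, Treil and Volberg proved that $\|\Pi_-\Pi_+\|<1$ is equivalent
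to the matrix $A_2$ condition \cite{TV1}. They also characterized the
compactness of $\Pi_-\Pi_+$ and disproved Peller's conjecture that it is
governed by $\log W$ \cite{TV2}. To our knowledge, no description in
terms of an unrestricted matrix density was available for $S_2$, or for
any $S_p$ with $1<p<\infty$.

The work closest to ours is \cite{TV2}. From the papers of Treil and
Volberg we take the function
\begin{equation}\label{K}
K(\la)=\log\det\mu(\la)-(\log\det W)(\la),
\end{equation}
the computation of its Laplacian, and its use for estimating outer
factors. These tools bound the oscillation of $U$ by $K^{1/2}$. This is
enough for compactness, but $K^{1/2}$ does not belong to $L^2(\nu)$
unless $K=0$. The additional step here is to separate the linear terms
and to show that the remainders are quadratic; see (\ref{second1}) and
(\ref{second2}).

\section{Proof of Theorem 1}

We begin with notation and two known theorems. Put
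\[
\ph_\la(z)=\frac{z-\la}{1-\bar\la z},\qquad
\|f\|_\la=\Big(\int|f|^2\,d\om_\la\Big)^{1/2}.
\]
A change of variable shows that for $f\in L^1$,
\begin{equation}\label{grad}
(1-|\la|^2)\,\partial f(\la)=\int f\,\bar\ph_\la\,d\om_\la,\qquad
(1-|\la|^2)\,\bar\partial f(\la)=\int f\,\ph_\la\,d\om_\la .
\end{equation}
The same formulas hold for measures. The letter $C$ denotes constants
that may depend on $r$, $p$ and $\mu$, but not on $\la$.

\begin{known}[Peller, see {\cite[Chapter 6]{Pel}}]\label{thC}
Let $1<p<\infty$ and $V\in L^\infty_{r\times r}$. Then $H_V\in S_p$ if
and only if $(1-|\la|^2)\,|\bar\partial V(\la)|\in L^p(\nu)$.
\end{known}

\begin{known}[Douglas, Sarason, see \cite{Dou}, \cite{Sar}, \cite{BS}]
\label{thD}
Let $V$ be unitary valued, and let $\|V-V(\la)\|_\la\to0$ as
$|\la|\to1$, that is, $V\in\mathrm{VMO}$. Then $\det V(\la)\ne0$ near
$\BT$, the operator $T_V$ is Fredholm, and
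\[
\Ind T_V=-\wind\det V .
\]
Here $\wind\det V$ is the winding number of the curve
$t\mapsto\det V(\rho t)$ for $\rho$ close to $1$.
\end{known}

\begin{dfn}
The \emph{phase function} of a Szeg\H o weight $W=F^*F=GG^*$ is the
unitary valued function $U=G^*F^{-1}$.
\end{dfn}

The next proposition and Lemma~\ref{l1} are essentially known, see
\cite{IR} and \cite{Pel}. We include the short proofs.

\begin{pro}\label{p1}
Let $\mu=Wm$, where $W$ is a Szeg\H o weight.

(1) The operator $\Pi_-:\CH_+\to\CH_-$ coincides with $H_U$ up to unitary
factors, and $\Ker T_U=F(\CH_+\cap\CH_-)$.

(2) $T_U$ has dense range. It is invertible if and only if $\|H_U\|<1$.
If $H_U$ is compact, then $T_U$ is Fredholm and
$\Ind T_U=\dim(\CH_+\cap\CH_-)$.
\end{pro}

\begin{proof}
The maps $f\mapsto Ff$ and $f\mapsto G^*f$ are unitary from $L^2(\mu)$
onto $L^2_r$. By Theorem~\ref{thA}, $F\CH_+=H^2_r$ and
$G^*\CH_-=H^2_{-,r}$. Since $G^*f=U(Ff)$, we get (1).

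For a vector polynomial $q$ we have $T_U(Fq)=\BP_+(G^*q)$. On polynomials
of degree at most $n$, the map $q\mapsto\BP_+(G^*q)$ is block triangular,
with the invertible matrix $G(0)^*$ on the diagonal. Hence the range of
$T_U$ contains all polynomials. The remaining assertions follow from
$T_U^*T_U=I-H_U^*H_U$.
\end{proof}

\begin{lem}\label{l1}
Let $\mu$ satisfy the Szeg\H o condition.

1) $E(\mu)<\infty$ if and only if $\Pi_-\Pi_+\in S_2$ and
$\|\Pi_-\Pi_+\|<1$. In this case
$E(\mu)=\det(I-\Pi_-\Pi_+\Pi_-)^{-1}$.

2) If $\|\Pi_-\Pi_+\|<1$, then $\mu_s=0$.
\end{lem}

\begin{proof}
1) Let $\Pi_{-,n}$ and $\Pi_{+,k}$ be the projections onto the spans of
$z^je$ with $-n\le j<0$ and with $0\le j<k$. Since the $D_n$ are Gram
determinants,
\[
\frac{D_{n+k}}{D_nD_k}=\det(I-\Pi_{-,n}\Pi_{+,k}\Pi_{-,n}).
\]
Put $A=\Pi_-\Pi_+\Pi_-$ and $A_n=\Pi_{-,n}A\Pi_{-,n}$. Letting
$k\to\infty$ and using Theorem~\ref{thA}, we obtain
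$D_n/\Gamma^n=\det(I-A_n)^{-1}$.

If $E=E(\mu)<\infty$, then $\tr A_n\le\log E$ and $\|A_n\|\le1-1/E$.
These bounds pass to the strong limit $A$. Conversely, if $A\in S_1$ and
$\|A\|<1$, then $A_n\to A$ in $S_1$, so $\det(I-A_n)\to\det(I-A)>0$.

2) If $\mu_s\ne0$, there are a compact set $Z\subset\BT$ with $m(Z)=0$
and a vector $e$ with $\langle\mu(Z)e,e\rangle>0$. By Fatou's theorem on
peak sets, some function $h$ in the disc algebra equals $1$ on $Z$ and
satisfies $|h|<1$ on $\overline\BD\setminus Z$. After composing it with
an automorphism of $\BD$ that fixes $1$, we may assume $h(0)=0$. Then
$h^ne\in\CH_+$ and $\bar h^ne\in\CH_-$. Both sequences converge in
$L^2(\mu)$ to $\chi_Ze\ne0$, so $\|\Pi_-\Pi_+\|=1$.
\end{proof}

Consider the Green operator
\[
(\CR h)(\la)=\frac2\pi\int_\BD\log\frac1{|\ph_\la(z)|}\;h(z)\,d\nu(z).
\]
We will use the Riesz decomposition theorem in this form: if $u\ge0$ is
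smooth and superharmonic in $\BD$ and $\int u(\rho t)\,dm(t)\to0$ as
$\rho\to1$, then
\begin{equation}\label{Riesz}
u=\CR\big(-(1-|z|^2)^2\,\partial\bar\partial u\big).
\end{equation}

\begin{lem}\label{l2}
If $h\in L^p(\nu)$, $1<p<\infty$, then $\CR h$ belongs to $L^p(\nu)$, is
bounded, and tends to $0$ as $|\la|\to1$.
\end{lem}

\begin{proof}
For $u=(1-|z|^2)^a$, $0<a<1$, formula (\ref{Riesz}) gives
\[
u=\CR\big(a(1-a|z|^2)u\big)\ge a(1-a)\,\CR u .
\]
The kernel of $\CR$ is symmetric, so the Schur test with the function
$(1-|z|^2)^{1/(pp')}$ shows that $\CR$ is bounded on $L^p(\nu)$.

The norm of $\log|\ph_\la|$ in $L^{p'}(\nu)$ is finite because $p'>1$,
and it does not depend on $\la$. Hence $\sup|\CR h|\le C\|h\|_{L^p(\nu)}$.
The last assertion is clear for compactly supported $h$, and follows in
general by approximation.
\end{proof}

\begin{lem}\label{l3}
Let $\mu$ satisfy the Szeg\H o condition, and define $K$ by (\ref{K}).

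1) $\ga\le\sqrt r$ and $K=\CR(\ga^2)$.

2) Condition (\ref{entropy}) holds if and only if $\ga\in L^2(\nu)$.

3) If $\ga\in L^p(\nu)$, $1<p<\infty$, then $K$ belongs to $L^p(\nu)$, is
bounded, and tends to $0$ as $|\la|\to1$. Moreover, $\mu_s=0$.
\end{lem}

\begin{proof}
1) By (\ref{grad}) and the Cauchy--Schwarz inequality, the matrix
$(1-|\la|^2)\mu(\la)^{-1/2}\partial\mu(\la)\mu(\la)^{-1/2}$ is a
contraction. So $\ga\le\sqrt r$. Since $\mu(\la)$ is harmonic and
selfadjoint,
\[
-\partial\bar\partial K
=\tr\big(\mu(\la)^{-1}\bar\partial\mu(\la)\,
\mu(\la)^{-1}\partial\mu(\la)\big)=(1-|\la|^2)^{-2}\ga^2 .
\]
The concavity of $\log\det$ gives
\begin{equation}\label{Jensen}
\log\det\mu(\la)\ge\log\det W(\la)\ge(\log\det W)(\la),
\end{equation}
so $K\ge0$. As $\rho\to1$, $\mu(\rho t)\to W(t)$ a.e. The functions
$\log^+\det\mu(\rho\,\cdot)$ are bounded in $L^2$, because the functions
$\tr\mu(\rho\,\cdot)$ are bounded in $L^1$. Hence they are uniformly
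integrable, and Fatou's lemma yields
$\limsup\int K(\rho t)\,dm(t)\le0$. Now apply (\ref{Riesz}).

2) The left-hand side of (\ref{entropy}) equals
\[
\int K(\rho t)\,dm(t)=\frac2\pi\int_\BD
\min\Big(\log\frac1\rho,\,\log\frac1{|z|}\Big)\ga^2\,d\nu .
\]
Divide by $\log(1/\rho)$ and use monotone convergence.

3) Since $\ga$ is bounded, $\ga^2\in L^p(\nu)$, and Lemma~\ref{l2}
applies. The matrix $W(\la)^{-1/2}\mu(\la)W(\la)^{-1/2}$ is at least $I$,
and by (\ref{Jensen}) its determinant is at most $e^{K(\la)}\le C$. Hence
$\mu(\la)\le CW(\la)$ in $\BD$. It follows that $\mu\le CWm$.
\end{proof}

We need two scalar estimates. For a measurable function $d\ge0$ on
$\BT\times\BT$, put
\[
[d]_p^p=\iint d(s,t)^p\,|s-t|^{-2}\,dm(s)\,dm(t).
\]
For a function $f$ on $\BT$, we write $[f]_p$ for this quantity with
$d(s,t)=|f(s)-f(t)|$. It is the seminorm of the Besov space $B^{1/p}_p$.

\begin{lem}\label{l4}
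Let $1<q<p<\infty$.

1) If $f$ is real and $[f]_p\le M$, then for every $N>0$ and $\la\in\BD$,
\[
\int e^{N|f-f(\la)|}\,d\om_\la\le C(p,M,N).
\]

2) For every $d\ge0$,
\[
\int_\BD\Big(\iint d(s,t)^q\,d\om_\la(s)\,d\om_\la(t)\Big)^{p/q}d\nu(\la)
\le C(p,q)\,[d]_p^p .
\]
\end{lem}

\begin{proof}
1) The seminorm $[f]_p$ is M\"obius invariant, so we may assume $\la=0$.
Let $f-f(0)=\sum_{j\ge0}f_j$ be the smooth Littlewood--Paley
decomposition, and put $a_j=2^{j/p}\|f_j\|_p$. Then
$\|(a_j)\|_{\ell^p}\le CM$, see \cite[Appendix 2]{Pel}. Bernstein's
inequality gives $\|f_j\|_\infty\le Ca_j$, whence
$\|f_j\|_k\le C2^{-j/k}a_j$ for $k\ge p$. By H\"older's inequality,
$\|f-f(0)\|_k\le CMk^{1/p'}$. Since $1/p'<1$, it remains to sum the
exponential series.

2) Put $a_\la(s)=(1-|\la|)/|s-\la|\le1$. Choose $\eps>0$ so that
$\eta=\eps q/(p-q)<1$. Then $\int a_\la^{-\eta}\,d\om_\la\le C$, and
H\"older's inequality gives
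\[
\Big(\iint d^q\,d\om_\la\,d\om_\la\Big)^{p/q}
\le C\iint d(s,t)^p\,a_\la(s)^\eps a_\la(t)^\eps\,
d\om_\la(s)\,d\om_\la(t).
\]
So it suffices to check that
\[
\int_\BD\frac{a_\la(s)^\eps a_\la(t)^\eps}{|s-\la|^2|t-\la|^2}\,dA(\la)
\le\frac C{|s-t|^2}.
\]
By symmetry, consider only the region $|s-\la|\le|t-\la|$. There
$a_\la(t)\le|s-\la|/|t-\la|$ and $|t-\la|\ge|s-t|/2$. The integrand is
therefore at most
\[
|s-\la|^{\eps-2}\max\big(|s-\la|,\,|s-t|/2\big)^{-2-\eps},
\]
and the integral of this function over the plane is $C|s-t|^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Part (1) and the last assertion of the theorem follow from the
equivalence of (a)--(d), Lemma~\ref{l1} and Lemma~\ref{l3}. We prove
that (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d)$\Rightarrow$(a).
By the same two lemmas, each of these conditions implies $\mu_s=0$. So we
assume that $\mu=Wm$.

For $\la\in\BD$, define
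\[
X=FF(\la)^{-1}-I,\qquad Y=G(\la)^{-1}G-I,\qquad Q_\la=G(\la)^*F(\la)^{-1}.
\]
The functions $X$ and $Y$ belong to $H^2_{r\times r}$ and vanish at
$\la$. The identity $UF=G^*$ takes the form
\begin{equation}\label{main}
U(I+X)=(I+Y^*)\,Q_\la .
\end{equation}

\smallskip
\noindent\emph{(a)$\Rightarrow$(b).}
By Proposition~\ref{p1}, $H_U\in S_p$ and $T_U$ is invertible. Put
$N=\|T_U^{-1}\|$. The operators $T_U^*T_U$ and $T_UT_U^*$ are unitarily
equivalent, and so are $H_U^*H_U$ and $H_{U^*}^*H_{U^*}$. Hence
$H_{U^*}\in S_p$. By Theorem~\ref{thC}, the bounded function
\[
g(\la)=(1-|\la|^2)\big(|\partial U(\la)|^2+|\bar\partial U(\la)|^2\big)^{1/2}
\]
belongs to $L^p(\nu)$. Put $\si(\la)=\|U-U(\la)\|_\la$. Then
$\si^2=r-|U(\la)|^2$, and (\ref{Riesz}) gives $\si^2=\CR(g^2)$. By
Lemma~\ref{l2}, $\si^2\in L^p(\nu)$.

Let $\psi$ be the inverse of $\ph_\la$. Put $\widetilde U=U\circ\psi$ and
write $X\circ\psi=z\,\Xi$, where $\Xi\in H^2_{r\times r}$. By
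(\ref{main}), the function $\widetilde U(I+z\Xi)$ has no positive Fourier
coefficients. Therefore, column by column,
\[
T_{\widetilde U}\,\Xi=-\BP_+\big(\bar z\,(\widetilde U-U(\la))\big).
\]
The operator $T_{\widetilde U}$ is unitarily equivalent to $T_U$, by
means of $h\mapsto(h\circ\psi)\sqrt{\psi'}$. We conclude that
\begin{equation}\label{Xsi}
\|X\|_\la\le N\si(\la)\le N\sqrt r .
\end{equation}

Put
\[
\beta=\int X\bar\ph_\la\,d\om_\la=(1-|\la|^2)F'(\la)F(\la)^{-1}.
\]
Multiply (\ref{main}) by $\bar\ph_\la$ and integrate against $\om_\la$.
The right-hand side gives $0$, so
\[
(1-|\la|^2)\,\partial U(\la)+U(\la)\beta
+\int\big(U-U(\la)\big)X\bar\ph_\la\,d\om_\la=0 .
\]
Thus $|U(\la)\beta|\le g+N\si^2$. The matrix $I-U(\la)^*U(\la)$ is
nonnegative and has trace $\si^2$. Together with (\ref{Xsi}), this yields
\begin{equation}\label{second1}
|\beta|\le|U(\la)\beta|+\si^2|\beta|\le g+N(1+\sqrt r)\,\si^2 .
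\end{equation}
Both terms on the right are in $L^p(\nu)$, which proves (b).

\smallskip
\noindent\emph{(b)$\Rightarrow$(c).}
Put $b=|F'F^{-1}|$. For every vector $v\ne0$, the gradient of
$\log|F(z)v|^2$ has length at most $2b(z)$. So the $\de$-distance between
the values of $F^*F$ at two points of $\BD$ is at most $2\int b\,|dz|$,
taken along any path that joins them. Letting the two points tend
radially to $\BT$, we get for a.e.\ $\theta$ and $h\in(0,\pi]$
\begin{align*}
\tfrac12\,\de\big(W(e^{i\theta}),W(e^{i(\theta+h)})\big)
\le{}&\int_0^{h/4}\Big(b\big((1-y)e^{i\theta}\big)
+b\big((1-y)e^{i(\theta+h)}\big)\Big)\,dy\\
&+\int_0^hb\big((1-h/4)e^{i(\theta+x)}\big)\,dx .
\end{align*}
Raise this to the power $p$ and integrate against $h^{-2}\,d\theta\,dh$.
To the radial terms we apply Hardy's inequality
\[
\int_0^\infty h^{-2}\Big(\int_0^hf\Big)^pdh
\le p^p\int_0^\infty f(y)^p\,y^{p-2}\,dy ,
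\]
and to the last term H\"older's inequality. It follows that the integral
in (\ref{Bp}) is at most $C\int_\BD b^p(1-|z|^2)^{p-2}\,dA$, which is
finite by (b).

\smallskip
\noindent\emph{(c)$\Rightarrow$(d).}
Put $d(s,t)=\de(W(s),W(t))$, and fix $q\in(1,p)$. Take a vector $v\ne0$
and put $w=\langle Wv,v\rangle$, $f=\log w$. Then
$|f(s)-f(t)|\le d(s,t)$, so $[f]_p\le[d]_p$. By Lemma~\ref{l4} and
Jensen's inequality,
\[
\Big(\int w^{q'}d\om_\la\Big)^{1/q'}\le Ce^{f(\la)}\le Cw(\la),
\]
where $C$ does not depend on $v$. We also have
$|w(s)-w(t)|\le d(s,t)\big(w(s)+w(t)\big)$. Hence, by (\ref{grad}) and
H\"older's inequality,
\begin{align*}
(1-|\la|^2)\,|\partial w(\la)|
&\le\iint|w(s)-w(t)|\,d\om_\la(s)\,d\om_\la(t)\\
&\le Cw(\la)\Big(\iint d^q\,d\om_\la\,d\om_\la\Big)^{1/q}.
\end{align*}
For a given $\la$, choose $v=W(\la)^{-1/2}u$ with $|u|=1$, so that
$w(\la)=1$. The norm of a matrix is at most twice its numerical radius.
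Taking the supremum over $u$, we obtain
\[
\ga(\la)\le C\Big(\iint d^q\,d\om_\la\,d\om_\la\Big)^{1/q}.
\]
Now (d) follows from part 2) of Lemma~\ref{l4}.

\smallskip
\noindent\emph{(d)$\Rightarrow$(a).}
By Lemma~\ref{l3}, $K$ is bounded, belongs to $L^p(\nu)$ and tends to $0$
at $\BT$. We have
\begin{align*}
F(\la)^{*-1}W(\la)F(\la)^{-1}&=I+\int X^*X\,d\om_\la,\\
G(\la)^{-1}W(\la)G(\la)^{*-1}&=I+\int YY^*\,d\om_\la .
\end{align*}
Since $\det F$ and $\det G$ are outer, both matrices have determinant
$e^{K(\la)}$. So both lie between $I$ and $e^{K(\la)}I$, and in
particular $\|Q_\la^{\pm1}\|\le e^{K(\la)/2}\le C$. The inequality
$\tr A\le\det(I+A)-1$, valid for $A\ge0$, gives
\[
\|X\|_\la^2+\|Y\|_\la^2\le2\big(e^{K(\la)}-1\big)\le CK(\la).
\]
By (\ref{main}), $U-Q_\la=Y^*Q_\la-UX$. Therefore
\begin{equation}\label{approx}
\|U-Q_\la\|_\la\le CK(\la)^{1/2}.
\end{equation}

We first show that $H_U\in S_p$. Write
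\[
U-Q_\la=Y^*Q_\la-Q_\la X-(U-Q_\la)X ,
\]
multiply by $\ph_\la$ and integrate against $\om_\la$. The term
$Q_\la X$ contributes $0$, so (\ref{grad}) and (\ref{approx}) give
\[
(1-|\la|^2)\,|\bar\partial U(\la)|
\le C\Big|\int Y\bar\ph_\la\,d\om_\la\Big|+CK(\la).
\]
On the other hand, $G(\la)^{-1}WG(\la)^{*-1}=(I+Y)(I+Y^*)$, whence
\[
(1-|\la|^2)\,G(\la)^{-1}\partial W(\la)\,G(\la)^{*-1}
=\int Y\bar\ph_\la\,d\om_\la+\int YY^*\bar\ph_\la\,d\om_\la .
\]
The left-hand side has Hilbert--Schmidt norm at most
$e^{K(\la)}\ga(\la)$, and the last integral has norm at most $CK(\la)$.
Consequently,
\begin{equation}\label{second2}
(1-|\la|^2)\,|\bar\partial U(\la)|\le C\big(\ga(\la)+K(\la)\big).
\end{equation}
By Theorem~\ref{thC}, $H_U\in S_p$.

It remains to prove that $\|H_U\|<1$, and here we argue as in \cite{Y}.
By (\ref{approx}), both $\|U-U(\la)\|_\la$ and $|U(\la)-Q_\la|$ tend to
$0$ as $|\la|\to1$. Thus Theorem~\ref{thD} applies to $U$, and
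\[
\|I-Q_\la^{-1}U(\la)\|<1
\]
in some annulus $\rho_0<|\la|<1$. In this annulus the eigenvalues of
$Q_\la^{-1}U(\la)$ lie in the right half-plane. The sum of their
principal arguments is a continuous branch of
$\arg\det\big(Q_\la^{-1}U(\la)\big)$, of modulus less than $r\pi/2$. So
on circles close to $\BT$, $\det U(\la)$ has the same winding number as
\[
\det Q_\la=\overline{\det G(\la)}\big/\det F(\la).
\]
This function is continuous and has no zeros in the whole disc. Hence
$\wind\det U=0$ and $\Ind T_U=0$. Since $T_U$ has dense range, it is
invertible. Proposition~\ref{p1} now gives (a).
\end{proof}

\section{Winding numbers and regular sequences}

Let us call a matrix polynomial $P$ \emph{admissible} if $\det P$ has no
zeros in $\BC\setminus\BT$.

\begin{thm}\label{th2}
Let $\mu=Wm$, where $W$ is a Szeg\H o weight, and let $1<p<\infty$. Then
$\Pi_-\Pi_+\in S_p$ if and only if
\begin{equation}\label{fact}
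W=P^*W_1P,\qquad P\text{ is admissible},\quad W_1\in\CB_p .
\end{equation}
For every such representation,
\[
\deg\det P=\dim(\CH_+\cap\CH_-)=-\wind\det U .
\]
\end{thm}

Polynomial factors of this kind go back to \cite{HS}. For vector
processes with compact $\Pi_-\Pi_+$ they appear in \cite{Pel90} and
\cite{TV2}. What is new in Theorem~\ref{th2} is the description of
$W_1$.

Consider a stationary Gaussian sequence $(x_j)$ in $\mathbb R^r$ whose
covariance matrices are the Fourier coefficients of a Szeg\H o weight
$W$. Let $I(n)$ be the mutual information between $(x_j)_{j<0}$ and
$(x_j)_{j\ge n}$. The sequence is called informationally regular if
$I(n)\to0$. For Gaussian sequences this is the same as absolute
regularity, also called $\beta$-mixing; see \cite[Chapter IV]{IR}.

\begin{cor}
$I(0)<\infty$ if and only if $W\in\CB_2$. The sequence is informationally
regular if and only if (\ref{fact}) holds with $p=2$.
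\end{cor}

Indeed, let $\Pi_+^{(n)}$ be the projection onto $z^n\CH_+$. By the
Gelfand--Yaglom formula (see \cite[Chapter IV]{IR}), $I(n)$ is finite if
and only if $\Pi_-\Pi_+^{(n)}$ is a Hilbert--Schmidt operator of norm
less than one, and then
\[
I(n)=-\tfrac12\log\det\big(I-\Pi_-\Pi_+^{(n)}\Pi_-\big).
\]
So the first assertion follows from Theorem~\ref{th1}. The operators
$\Pi_+-\Pi_+^{(n)}$ have finite rank, and $\Pi_+^{(n)}\to0$ strongly.
Hence $I(n)\to0$ if and only if $\Pi_-\Pi_+\in S_2$, and
Theorem~\ref{th2} applies. \hfill$\Box$

\smallskip
A matrix measure with $\mu(\BT)=I$ and all $D_n>0$ has Verblunsky
coefficients $\alpha_j$, $j\ge0$. They are strict contractions, and
\[
D_{n+1}/D_n=\prod_{j<n}\det(I-\alpha_j^*\alpha_j),
\]
see \cite{DPS}.

\begin{cor}
For such a measure, $\sum_j(j+1)|\alpha_j|^2<\infty$ if and only if
$\mu=Wm$ with $W\in\CB_2$.
\end{cor}

Indeed, by Theorem~\ref{thA}, either condition implies $\Gamma>0$. Then
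$\log E(\mu)=-\sum_j(j+1)\log\det(I-\alpha_j^*\alpha_j)$, and we apply
Theorem~\ref{th1}. \hfill$\Box$

\smallskip
For $r=1$, condition (\ref{Bp}) means that $\log W\in B_p^{1/p}$. For
matrices only one implication survives. This is the counterpart, for the
strong Szeg\H o theorem, of the counterexample in \cite{TV2}.

\begin{thm}\label{th3}
(1) If $W\in\CB_p$, then the entries of $\log W$ belong to $B^{1/p}_p$.

(2) For every $r\ge2$ there is a weight $W$ such that $\det W\equiv1$,
$W^{\pm1}\in L^q$ for all $q<\infty$ and $\log W\in H^{1/2}$, but
$W\notin\CB_p$ for all $p$. In particular, $E(Wm)=\infty$.
\end{thm}

\begin{proof}[Proof of Theorem 2]
We first find out how a polynomial factor changes the phase function.
Suppose that $W=P^*W_1P$, where $P$ is admissible of degree $n$ and
$W_1=F_1^*F_1=G_1G_1^*$ is a Szeg\H o weight with phase function $U_1$.
Put $k=\deg\det P$. The determinant of $F_1P$ is outer, so we may take
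$F=F_1P$.

The function $Z=z^nP^*G_1$ belongs to $H^2_{r\times r}$, and $ZZ^*=W$.
Hence $B=G^{-1}Z$ is unitary valued. Its entries belong to the Smirnov
class, so $B$ is inner. The zeros of $\det P$ lie on $\BT$, and therefore
$\overline{\det P}=c\,z^{-k}\det P$ on $\BT$, with $|c|=1$. Comparing the
inner factors of $\det Z$ and $\det(GB)$, we see that $\det B$ is a
constant multiple of $z^{nr-k}$. Then $z^{nr-k}B^*$ is analytic, so $B$
is a polynomial. From $G^*=BZ^*$ we obtain
\begin{equation}\label{UVU}
U=VU_1,\qquad V=z^{-n}B,\qquad\det V=\mathrm{const}\cdot z^{-k}.
\end{equation}

Since $V$ is a trigonometric polynomial, $H_U$ differs from
$\BP_-VH_{U_1}$ by an operator of finite rank. The same is true with the
roles of $U$ and $U_1$ exchanged and $V^*$ in place of $V$. Hence
$H_U\in S_p$ if and only if $H_{U_1}\in S_p$. In this case $T_U$ and
$T_{U_1}$ are Fredholm by Proposition~\ref{p1}. The operator
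$T_U-T_VT_{U_1}$ has finite rank, and $\wind\det V=-k$. Therefore
\begin{equation}\label{indshift}
\Ind T_U=\Ind T_{U_1}+k .
\end{equation}

Now suppose that (\ref{fact}) holds. By Theorem~\ref{th1} and its proof,
$H_{U_1}\in S_p$, $T_{U_1}$ is invertible and $U_1\in\mathrm{VMO}$. So
$H_U\in S_p$, $\Ind T_U=k$ and, by (\ref{UVU}), $U\in\mathrm{VMO}$.
Proposition~\ref{p1} and Theorem~\ref{thD} give the stated formulas for
$k$.

Conversely, let $H_U\in S_p$. We use induction on
$\Ind T_U=\dim(\CH_+\cap\CH_-)$. If this number is $0$, then $T_U$ is
invertible and $W\in\CB_p$ by Theorem~\ref{th1}. Suppose that it is
positive. For $f\in\CH_+$, put
\[
f_0=F(0)^{-1}(Ff)(0)\in\BC^r,\qquad Lf=\bar z\,(f-f_0).
\]
Then $FLf\in H^2_r$. If $G^*f\in H^2_{-,r}$, then also
$G^*Lf\in H^2_{-,r}$. So $L$ acts on the finite dimensional space
$\CH_+\cap\CH_-$ and has an eigenvector $f$ there, say $Lf=af$. This
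means that $(1-az)f=e$, where $e=f_0\ne0$. We normalize $f$ so that
$|e|=1$.

If $|a|>1$, the identity $(1-az)Ff=Fe$ gives $F(1/a)e=0$. If $|a|<1$,
the identity $e^*G=(z-\bar a)\,\bar zf^*G$, in which $\bar zf^*G$ has
entries in $H^2$, gives $e^*G(\bar a)=0$. Both conclusions are
impossible, so $|a|=1$.

The polynomial $P_1=I-az\,ee^*$ is admissible, with $\det P_1=1-az$. The
function
\[
F_1=FP_1^{-1}=F(I-ee^*)+(Ff)e^*
\]
belongs to $H^2_{r\times r}$, and its determinant $\det F/(1-az)$ is
outer. Hence $W_1=F_1^*F_1$ is a Szeg\H o weight, and $W=P_1^*W_1P_1$. By
the first part of the proof, $H_{U_1}\in S_p$, and (\ref{indshift}) gives
$\Ind T_{U_1}=\Ind T_U-1$. Apply the induction hypothesis to $W_1$, and
note that a product of admissible polynomials is admissible.
\end{proof}

\begin{proof}[Proof of Theorem 3]
(1) If $\de(A,B)=\tau$, then $e^{-\tau}A\le B\le e^\tau A$. The logarithm
is operator monotone, so $\|\log A-\log B\|\le\tau$.

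(2) It suffices to consider $r=2$ and then add an identity block. On
$\overline\BD\setminus\{1\}$, put
\[
\ell=\log\frac4{|1-z|},\qquad u=\ell^{1/3},\qquad
v=\frac{\max(\sin\ell,0)}\ell,\qquad
S=\begin{pmatrix}u&v\\v&-u\end{pmatrix}.
\]
The gradients of $u$ and $v$ are $O(\ell^{-2/3}|1-z|^{-1})$, so they are
square integrable in $\BD$. Hence $S|_\BT\in H^{1/2}$. Let $W=e^S$ on
$\BT$, and put $\kappa=(u^2+v^2)^{1/2}$. Then $\det W=1$, and
$\|W^{\pm1}\|=e^\kappa$ belongs to all $L^q$, $q<\infty$. Since
$S^2=\kappa^2I$, the lower right entry of $W$ is
\[
w=\cosh\kappa-\frac u\kappa\sinh\kappa
=e^{-\kappa}+\Big(1-\frac u\kappa\Big)\sinh\kappa
\ge\frac{v^2}{2\kappa^2}\sinh\kappa .
\]

Consider the arcs of the upper semicircle
\[
I_n=\{-\pi\le\ell-2\pi n\le0\},\qquad
J_n=\{\pi/6\le\ell-2\pi n\le5\pi/6\}.
\]
On $I_n$ we have $v=0$, so $w=e^{-u}\le\exp(-n^{1/3})$. On $J_n$ we have
$v\ge1/(2\ell)$ and $\kappa\ge\ell^{1/3}$, so $w\ge1$ for large $n$. Thus
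$\de(W(s),W(t))\ge n^{1/3}$ on $I_n\times J_n$. The lengths of both arcs
and their distances from $1$ are comparable to $e^{-2\pi n}$. It follows
that the integral in (\ref{Bp}) is at least $c\,n^{p/3}$ for all large
$n$, where $c>0$. So it diverges, and $E(Wm)=\infty$ by
Theorem~\ref{th1}.
\end{proof}

\section{Some related questions}

\noindent{\bf Problem 1.}\enspace Let $W$ be the spectral density of a
vector process with continuous time. The correlations at a lag $\tau>0$
are described by the Hankel operator with symbol $e^{i\tau x}U(x)$. Does
this operator belong to $S_p$ for some $\tau$ exactly when $W=P^*W_1P$,
where $P$ is entire of exponential type and $W_1$ satisfies the analogue
of (\ref{Bp}) on the line?

The corresponding Toeplitz operator can be semi-Fredholm of infinite
index, so the induction in the proof of Theorem~\ref{th2} is not
available. One expects the mean winding numbers of \cite{Y} to take the
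place of $\deg\det P$.

\smallskip
\noindent{\bf Problem 2.}\enspace Johansson \cite{Joh} proved the strong
Szeg\H o formula for scalar symbols $e^f$ with complex $f\in H^{1/2}$.
What is the corresponding class of unbounded matrix symbols that are not
selfadjoint?

\smallskip
\noindent{\bf Problem 3.}\enspace Find two-sided estimates of
$\log E(\mu)$ in terms of $W$, with constants that depend neither on $r$
nor on the angle between the past and the future.

For $r=1$, $\log E(Wm)$ equals $\pi^{-1}\int_\BD|F'F^{-1}|^2\,dA$. For
matrices these quantities are finite simultaneously, by
Theorem~\ref{th1}, but they are not comparable. If
$F=\left(\begin{smallmatrix}1&Nz\\0&1\end{smallmatrix}\right)$, $N>0$,
then the first is $\log(1+N^2)$ and the second is $N^2$.

\begin{thebibliography}{99}

\bibitem{BS} A. B\"ottcher, B. Silbermann, \emph{Analysis of Toeplitz
Operators}, 2nd ed., Springer, 2006.

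\bibitem{DPS} D. Damanik, A. Pushnitski, B. Simon, The analytic theory of
matrix orthogonal polynomials, \emph{Surv. Approx. Theory} 4 (2008),
1--85.

\bibitem{Dou} R. G. Douglas, \emph{Banach Algebra Techniques in the
Theory of Toeplitz Operators}, CBMS Regional Conf. Ser. Math. 15, Amer.
Math. Soc., 1973.

\bibitem{GI} B. L. Golinskii, I. A. Ibragimov, On Szeg\H o's limit
theorem, \emph{Math. USSR Izv.} 5 (1971), 421--444.

\bibitem{HL} H. Helson, D. Lowdenslager, Prediction theory and Fourier
series in several variables, \emph{Acta Math.} 99 (1958), 165--202.

\bibitem{HS} H. Helson, D. Sarason, Past and future, \emph{Math. Scand.}
21 (1967), 5--16.

\bibitem{Ibr} I. A. Ibragimov, On a theorem of G. Szeg\H o, \emph{Mat.
Zametki} 3 (1968), 693--702.

\bibitem{IR} I. A. Ibragimov, Yu. A. Rozanov, \emph{Gaussian Random
Processes}, Springer, 1978.

\bibitem{Joh} K. Johansson, On Szeg\H o's asymptotic formula for Toeplitz
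determinants and generalizations, \emph{Bull. Sci. Math.} 112 (1988),
257--304.

\bibitem{Pel90} V. V. Peller, Hankel operators and multivariate
stationary processes, \emph{Proc. Sympos. Pure Math.} 51, Part 1, Amer.
Math. Soc., 1990, 357--371.

\bibitem{Pel} V. V. Peller, \emph{Hankel Operators and Their
Applications}, Springer, 2003.

\bibitem{PK} V. V. Peller, S. V. Khrushchev, Hankel operators, best
approximations, and stationary Gaussian processes, \emph{Russian Math.
Surveys} 37 (1982), no.~1, 61--144.

\bibitem{Sar} D. Sarason, Functions of vanishing mean oscillation,
\emph{Trans. Amer. Math. Soc.} 207 (1975), 391--405.

\bibitem{Sim} B. Simon, \emph{Orthogonal Polynomials on the Unit Circle,
Part 1}, Amer. Math. Soc., 2005.

\bibitem{TV1} S. Treil, A. Volberg, Wavelets and the angle between past
and future, \emph{J. Funct. Anal.} 143 (1997), 269--308.

\bibitem{TV2} S. Treil, A. Volberg, Completely regular multivariate
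stationary processes and the Muckenhoupt condition, \emph{Pacific J.
Math.} 190 (1999), 361--382.

\bibitem{Wid} H. Widom, Asymptotic behavior of block Toeplitz matrices
and determinants. II, \emph{Adv. Math.} 21 (1976), 1--29.

\bibitem{WM} N. Wiener, P. Masani, The prediction theory of multivariate
stochastic processes. I, \emph{Acta Math.} 98 (1957), 111--150.

\bibitem{Y} D. V. Yakubovich, Vector semi-Fredholm Toeplitz operators and
mean winding numbers, \emph{Nagoya Math. J.} 195 (2009), 57--75.

\end{thebibliography}

\end{document}
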